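\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wnorm}[1]{\left\|#1\right\|_{w}}
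\newcommand{\tvnorm}[1]{\left\|#1\right\|_{\mathrm{TV}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\name}{name}

\title{Smooth Realization of Measure Preserving Transformations
       \\ on the Open Disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Given an automorphism $T$ of a standard probability space $(X,\mu)$,
  von Neumann's \emph{realization problem} asks for an isomorphism
  \begin{equation*}
    (X,\mu,T) \simeq (M,m,f),
  \end{equation*}
  where $f$ is a diffeomorphism of a manifold $M$ and $m$ is a smooth
  invariant probability measure.
  In \cite{lt} and \cite{cm}, such models were obtained with $f$ a
  homeomorphism of the torus.
  For diffeomorphisms of compact manifolds there are obstructions, the
  oldest one being entropy.
  We prove that on the open two dimensional disc, every aperiodic $T$
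  is isomorphic to an area preserving $C^\infty$ diffeomorphism.
  On the torus and on the sphere, every aperiodic $T$ is isomorphic to
  an area preserving homeomorphism which is differentiable at every
  point and $C^\infty$ outside a single point.

  We also determine all the invariant measures of our models when $T$
  is ergodic.
  In this case, the model on the torus is minimal and uniquely
  ergodic, and $T$ is isomorphic to a uniquely ergodic area preserving
  $C^\infty$ diffeomorphism of the open annulus.
\end{abstract}

\section{Introduction}

In this paper, we solve the \emph{smooth realization problem} for the
open disc $\DD \subset \RR^2$, by showing that every aperiodic
automorphism of a standard probability space has an area preserving
$C^\infty$ model on $\DD$.
The proof combines the approximation by conjugation method of Anosov
and Katok (see \cite{ak}) with modifications which are large in the
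$C^1$ sense, but are confined to a sequence of very small discs.

The problem goes back to von Neumann, who suggested in \cite{vn} that
abstract measure preserving systems should have continuous, and
perhaps continuously differentiable, models (see the introduction of
\cite{fw}).
Continuous models do exist.
Lind and Thouvenot realized every aperiodic ergodic automorphism of
finite entropy by an area preserving homeomorphism of $\TT^2$, and
Chandgotia and Meyerovitch removed the hypotheses of ergodicity and
finite entropy (see \cite{lt} and Theorem 1.4 of \cite{cm}).
One may also ask that the model be \emph{strictly ergodic}, that is,
minimal and uniquely ergodic.
By refining Rees's construction of a minimal homeomorphism with
positive entropy, B\'eguin, Crovisier and Le Roux obtained such models
on $\TT^2$ for the ergodic systems which have an irrational rotation
as a factor (see \cite{rees, bcl1, bcl2}).
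In \cite{bcl1}, they ask how regular a strictly ergodic homeomorphism
of $\TT^2$ with positive entropy can be.
By a theorem of Katok, it cannot be a $C^{1+\alpha}$ diffeomorphism
(see \cite{katok}).

Smooth models on compact manifolds do not always exist.
Kushnirenko showed that they must have finite entropy (see
\cite{kushnirenko}), and the recent preprint \cite{openai} gives an
ergodic system of zero entropy with no smooth volume preserving model
on any compact manifold.
Positive results concern particular classes, such as the circular
systems of Foreman and Weiss (see \cite{fw}).
In the non compact case, Arnoux, Ornstein and Weiss proved that every
ergodic \emph{flow} is isomorphic to a $C^\infty$ flow on some open
surface (see \cite{aow}).
This does not settle the problem for transformations, since many of
them, odometers for instance, do not embed in a flow.
Moreover, the Poincar\'e--Bendixson theorem prevents their surface
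from being a disc.
We know of no published analogue of their theorem for transformations.

Our main result is stated for $M = \TT^2$ and $M = S^2$, with the
normalized area $m$.
We fix any sequence $B_0, B_1, \dotsc$ of disjoint non empty open
sets, avoiding the poles in the case of the sphere, and show that for
every aperiodic $T$,
\begin{equation*}
  (X,\mu,T) \simeq (M,\, m,\, b \circ F),
\end{equation*}
where $F$ is an area preserving $C^\infty$ diffeomorphism of $M$, and
$b$ is a homeomorphism which is a compactly supported area preserving
$C^\infty$ diffeomorphism on each $B_n$ and the identity elsewhere
(see Theorem \ref{th:main}).
If the sets $B_n$ shrink to a point fast enough, then $b \circ F$ is
differentiable everywhere and $C^\infty$ outside one point.
For ergodic $T$, the model on the torus is strictly ergodic.
So the realization theorems on $\TT^2$ quoted above all hold, without
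restrictions on entropy or spectrum, for everywhere differentiable
maps with only one singular point.
In view of the obstructions just mentioned, this point cannot be
removed in general.

Placing the singular point at a pole of the sphere, we obtain the
$C^\infty$ models on the open disc (Theorem \ref{th:disc}).
Removing both poles, we obtain a smooth Jewett--Krieger theorem: every
aperiodic ergodic automorphism is isomorphic to a $C^\infty$
diffeomorphism of the open annulus whose only invariant probability
measure is the area.

Besides \cite{ak}, the proof uses three earlier ideas.
A conjugacy supported on a tower changes a map only at the ends of the
tower; this is the basic device of the Denjoy--Rees technique (see
\cite{rees, bcl1}).
Invariant measures are controlled by equidistributing the orbits of a
circle action, as done by Fathi and Herman and by Fayad and Katok (see
\cite{fh, fk}).
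And the isomorphism is obtained as a limit of couplings, in the spirit
of Burton and Rothstein (see \cite{br}).
What we add is a way to choose the base of each tower.
It is a thin spiral, so well distributed that it imposes no
periodicity on $T$, and it is contracted along itself into a
prescribed open set by a diffeomorphism whose support has small area.

Section \ref{sec:prelim} collects the geometric lemmas and introduces
the towers.
Section \ref{sec:main} contains the inductive step and the proof of
the main theorem.
Section \ref{sec:open} deals with the open disc and the open annulus.

\section{Preliminaries}
\label{sec:prelim}

Here we fix the notation, construct the diffeomorphisms which serve as
building blocks, and define the finite approximations of an
isomorphism.

Throughout, $T$ is an \emph{aperiodic automorphism} of a standard
probability space $(X,\mu)$.
That is, $T$ is invertible, it preserves $\mu$, and its periodic
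points form a null set.
Then $\mu$ has no atoms, and we may assume that $X = [0,1]$.
Identities between measurable maps hold almost everywhere.
Partitions are finite and Borel, and $\cP(y)$ is the atom of the
partition $\cP$ which contains $y$.
We shall often use the following fact.
If two functions with finitely many values, defined on non atomic
standard measure spaces, take each value on sets of equal measure,
then some isomorphism between the spaces carries one function to the
other.

The surface $M$ is either $\TT^2$ or $S^2$, with its usual distance
$d$.
We use coordinates $(\theta,r) \in \TT \times [0,1]$, where
$\TT = \RR/\ZZ$.
On the torus, the circles $r = 0$ and $r = 1$ are identified.
On the sphere, $(\theta,r)$ stands for the point
$(2\sqrt{r(1-r)}\,e^{2\pi i\theta},\, 2r-1)$.
In both cases the normalized area is $m = d\theta\,dr$, and
\begin{equation*}
  R_t(\theta,r) = (\theta + t, r)
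\end{equation*}
is a circle action by isometries.
We write $A = \TT \times (0,1)$, and $\ell_r$ for the uniform
probability measure on the circle of height $r$.
The set $Z$ consists of the two poles if $M = S^2$, and is empty if
$M = \TT^2$.

Let $\cG$ be the group of $C^\infty$ diffeomorphisms of $M$ which
preserve $m$ and fix each point of $Z$.
With the $C^\infty$ topology, it is a completely metrizable
topological group.
For an open set $V \subset M \setminus Z$, the subgroup $\cG(V)$
consists of the elements with compact support in $V$.

We denote by $\tvnorm{\cdot}$ the total variation norm.
Fixing a dense sequence $(\varphi_i)_{i \geq 1}$ in the unit ball of
$C(M)$, we put, for a signed measure $\nu$ on $M$,
\begin{equation*}
  \wnorm{\nu}
  =
  \sum_{i \geq 1} 2^{-i} \left| \int \varphi_i \, d\nu \right|
  \leq
  \tvnorm{\nu}.
\end{equation*}
This norm induces the weak-$*$ topology on the probability measures of
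$M$, and distances between them always refer to it.
Let $\Delta$ be the convex hull of $m$ and the Dirac measures
$\delta_z$ with $z \in Z$.
Each element of $\cG$ preserves each measure in $\Delta$.
For a map $f \colon M \to M$, the empirical measures are
\begin{equation*}
  \sigma_f^n(y) = \frac{1}{n} \sum_{i=0}^{n-1} \delta_{f^i y}.
\end{equation*}

\subsection{Permutations of Squares}

Permutations of squares are smoothed in \cite{ak}.
We need a version in which the sides of the squares are transverse to
the orbits of $R_t$, so that no orbit spends much time near them.

\begin{definition}[Squares and Cores]
  Let $D \geq 4$ be an integer.
  The curves $D(\theta + r) \in \ZZ$ and $D(\theta - r) \in \ZZ$ bound
  closed squares of area $1/(2D^2)$, which we call \emph{$D$-squares}.
  On the sphere, we only consider those contained in $A$.
  For $0 < s < 1$, the \emph{core} $Q^s$ of a $D$-square $Q$ is the
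  concentric closed square obtained by scaling $Q$ by $s$, and
  \begin{equation*}
    \Sigma(D,s) = \bigcup_Q \,(Q \setminus Q^s).
  \end{equation*}
  A family of $D$-squares is \emph{connected} when any two of its
  members are joined, within the family, by a chain in which
  consecutive squares share a side.
\end{definition}

\begin{lemma}
  \label{le:margin}
  For every $r$, we have $\ell_r(\Sigma(D,s)) \leq 2(1-s)$.
  If $D$ is prime to $q$ and $1 - s < 1/q$, then each orbit of
  $R_{1/q}$ has at most two points in $\Sigma(D,s)$.
\end{lemma}

\begin{proof}
  At a point of $\Sigma(D,s)$, one of the numbers $D(\theta \pm r)$ is
  at distance less than $(1-s)/2$ from $\ZZ$.
  Under $\ell_r$, each of these numbers is uniformly distributed
  modulo $1$.
  Along an orbit of $R_{1/q}$, with $D$ prime to $q$, each of them
  takes $q$ equally spaced values modulo $1$.
\end{proof}

\begin{lemma}
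  \label{le:permutation}
  Let $\cS$ be a connected family of $D$-squares, $\pi$ a permutation
  of $\cS$ and $0 < s < 1$.
  There is $h \in \cG$, supported in the union of the squares of
  $\cS$, such that $h(Q^s) = (\pi Q)^s$ for every $Q \in \cS$.
\end{lemma}

\begin{proof}
  Since $\cS$ is connected, its permutations are products of
  transpositions of squares which share a side.
  So it is enough to exchange the cores of two such squares by a
  diffeomorphism supported in the interior of the rectangle they form.

  Put the origin at the center of this rectangle.
  Choose a norm $N$, smooth away from the origin, whose closed unit
  ball lies in the interior of the rectangle and whose open unit ball
  contains both cores.
  A rescaled $\ell^p$ norm, with $p$ large and even, will do.
  On the punctured plane, the Hamiltonian flow of $N^2$ commutes with
  all homotheties, including $-\id$.
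  Hence its orbits have a common period $t_0$, and its time $t_0/2$
  map is $-\id$.
  Take $u_0 < 1$ such that $N^2 < u_0$ on the cores, and a smooth
  function $\psi$ with $\psi(u) = u$ for $u \leq u_0$ and $\psi$
  constant for $u \geq 1$.
  The time $t_0/2$ map of the Hamiltonian $\psi(N^2)$ is the identity
  where $N \geq 1$, and is $-\id$ where $N^2 < u_0$.
  It therefore extends smoothly to the origin and exchanges the cores.
\end{proof}

\begin{remark}
  \label{re:quotient}
  If $D \geq 4q$ is a multiple of $q$, the same proof works in the
  annulus $A/R_{1/q}$.
  The resulting diffeomorphism is a product of diffeomorphisms
  supported in embedded rectangles.
  So it lifts to an element of $\cG(A)$ which commutes with $R_{1/q}$.
\end{remark}

\begin{lemma}
  \label{le:smoothing}
  Let $V \subset M \setminus Z$ be open and connected, $G \subset V$
  compact, $h_*$ an automorphism of $(M,m)$ equal to the identity
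  outside $G$, and $\gamma > 0$.
  There are $D_0$ and $s_0 < 1$ such that, for all $D \geq D_0$ and
  $s_0 \leq s < 1$, some $h \in \cG(V)$ has the following properties.
  \begin{enumerate}
    \item
      $m\{v : d(hv, h_*v) \geq \gamma\} < \gamma$.
    \item
      If $v \notin \Sigma(D,s)$, then either $d(hv,v) < \gamma$, or
      both $v$ and $hv$ are at distance less than $\gamma$ from $G$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Take a compact connected set $K$ with $G \subset K \subset V$.
  Let $\cS$ be the family of $D$-squares which meet $K$, and $\cS_0$
  the family of those which meet $G$.
  For large $D$, the squares of $\cS$ cover $K$, lie in $V$ and have
  diameter less than $\gamma$.
  The family $\cS$ is connected, because $K$ is connected and the
  squares which contain any given point of $K$ form a connected
  family.

  For a Borel set $Y \subset G$, let $[Y] \subset \cS_0$ be the family
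  of squares having more than half of their area in $Y$.
  The averages of an integrable function over the $D$-squares converge
  to it in $L^1$.
  So the symmetric difference between $Y$ and the union of $[Y]$ has
  area tending to zero as $D \to \infty$.

  Let $\{C_j\}$ be a partition of $M$ into sets of diameter less than
  $\gamma$.
  The families $[G \cap h_*^{-1}C_j]$ are pairwise disjoint, and so
  are the families $[G \cap C_j]$.
  For each $j$, the cardinalities of the two families differ by
  $o(D^2)$.
  Hence there is a permutation $\pi$ of $\cS_0$ which, for every $j$,
  sends all but $o(D^2)$ members of $[G \cap h_*^{-1}C_j]$ into
  $[G \cap C_j]$.
  Extend $\pi$ by the identity to $\cS$, and let $h$ be given by Lemma
  \ref{le:permutation}.

  A point outside $\Sigma(D,s)$ is either fixed by $h$ or lies in the
  core of a square of $\cS$, and this gives item 2.
  Now discard a set of area at most $1 - s^2 + o(1)$.
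  For the remaining points $v \in G$, both $hv$ and $h_*v$ lie in the
  same $C_j$.
  The remaining points $v \notin G$ lie in no square of $\cS_0$, and
  satisfy $d(hv,v) < \gamma$.
  This gives item 1.
\end{proof}

\subsection{Circle Actions}

If $k \in \cG$ commutes with $R_{1/q}$, then the circle action
$kR_tk^{-1}$ still contains the map $R_{p/q}$.
We shall use this freedom twice.
The first use is a form of the constructions of \cite{fh} and of
Section 3 of \cite{fk}.

\begin{lemma}
  \label{le:equidistribution}
  Given $q \geq 1$ and $\varepsilon > 0$, there is $k \in \cG$
  commuting with $R_{1/q}$ such that
  $\dist(k_*\ell_r, \Delta) < \varepsilon$ for every $r \in [0,1]$.
\end{lemma}

\begin{proof}
  Let $D$ be a large multiple of $q$.
  On the torus, take $k(\theta,r) = (\theta, r + D\theta)$.
  Any given non trivial Fourier coefficient of $k_*\ell_r$ vanishes
  for all $r$ once $D$ is large, and the conclusion follows.

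  On the sphere, all the measures involved are invariant by $R_{1/q}$,
  so it is enough to compare their projections to $M/R_{1/q}$.
  There, the $D$-squares form a connected family with $2D-3$ rows.
  Each row has $D/q$ squares, centered at one of the heights $i/(2D)$
  with $2 \leq i \leq 2D-2$.
  Fix a partition $C_1, \dotsc, C_l$ of $M/R_{1/q}$ into sets with
  small diameter and null boundary.
  List the squares, beginning with those centered in $C_1$, then those
  centered in $C_2$, and so on.
  Distribute this list cyclically among $2D-3$ groups.
  Each group gets $D/q$ squares, and for each $j$, the numbers of
  squares centered in $C_j$ in any two groups differ by at most one.
  So, as $D \to \infty$, the proportion of such squares tends to the
  normalized area of $C_j$, uniformly over the groups.

  Take a permutation which sends the rows onto the groups, and let $k$
  be given by Remark \ref{re:quotient}.
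  We split $\ell_r$ into three parts.
  The part in $\Sigma(D,s)$ has mass at most $2(1-s)$.
  The part outside all the squares is not moved by $k$, and lies at
  heights within $1/D$ of $0$ or $1$.
  The remaining part gives equal mass to all the cores of any one row,
  because $\ell_r$ is invariant by $R_{1/D}$.
  In the quotient, its image is therefore a combination of probability
  measures, each one giving equal mass to the cores of one group.
  These measures are as close as we wish to the area, provided that
  the sets $C_j$ are small and then $D$ is large.
  Taking $s$ close to $1$ finishes the proof.
\end{proof}

The second use is to hide a long spiral inside a small open set, while
leaving most of each circle in place.

\begin{lemma}
  \label{le:spiral}
  Let $q \geq 1$, $0 < \varepsilon < 1/2$, and let $B \subset M$ be
  open and non empty.
  For every large enough integer $L$, there is $c \in \cG(A)$
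  commuting with $R_{1/q}$ such that
  \begin{equation*}
    \ell_r(\supp c) < \varepsilon
    \text{ for all } r,
    \qquad
    c(Lr, r) \in B
    \text{ for } \varepsilon \leq r \leq 1 - \varepsilon.
  \end{equation*}
\end{lemma}

\begin{proof}
  For large $L$, there is $r_0 \in (0,1)$ with $(Lr_0,r_0) \in B$.
  Use on $A$ the coordinates $u = \theta - Lr$ and $r$, in which
  $m = du\,dr$.
  Let $\psi_1$ be a smooth $1/q$-periodic function on $\TT$, equal to
  $u$ near $u = 0$, whose support has length less than $\varepsilon$.
  Let $\psi_2$ be a smooth function with compact support in $(0,1)$,
  equal to $r_0 - r$ on an interval containing $r_0$ and
  $[\varepsilon, 1-\varepsilon]$.
  The vector field
  \begin{equation*}
    \psi_1'(u)\,\psi_2(r)\,\partial_r
    -
    \psi_1(u)\,\psi_2'(r)\,\partial_u
  \end{equation*}
  is divergence free and invariant by $R_{1/q}$.
  On the line $u = 0$, it equals $\psi_2(r)\,\partial_r$.
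  So its flow contracts the segment $u = 0$,
  $\varepsilon \leq r \leq 1-\varepsilon$, to the point of height
  $r_0$ on this line.
  Let $c$ be its time $t$ map, with $t$ large.
\end{proof}

\subsection{Couplings}

Let $\cJ$ be the set of probability measures on $X \times M$ with
marginals $\mu$ and $m$.
It is compact in the weak-$*$ topology, which we metrize by a distance
$\rho$ such that $\rho(J,J') \leq \tvnorm{J - J'}$.
Since the marginals are fixed, approximating indicators by continuous
functions shows that $J \mapsto J(E \times P)$ is continuous for all
Borel sets $E \subset X$ and $P \subset M$.
These functions separate points, so they generate the topology of
$\cJ$.

The same approximation shows that if automorphisms $H_n$ of $(M,m)$
converge in measure to an automorphism $H$, then
$m(H_n^{-1}P \mathbin{\triangle} H^{-1}P) \to 0$ for every Borel set
$P$.
In this case, $(\id \times H_n)_*J_n \to (\id \times H)_*J$ whenever
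$J_n \to J$ in $\cJ$.

\begin{definition}[Prediction Errors]
  For $J \in \cJ$, a partition $\cP$ of $M$ and a partition $\xi$ of
  $X$, let
  \begin{align*}
    e(J,\cP) &= \inf_\beta J\{(x,y) : \cP(y) \neq \beta(x)\},
    \\
    e(J,\xi) &= \inf_{\beta'} J\{(x,y) : \xi(x) \neq \beta'(y)\},
  \end{align*}
  where $\beta \colon X \to \cP$ and $\beta' \colon M \to \xi$ range
  over the measurable maps.
\end{definition}

Being infima of continuous functions, both errors are upper
semicontinuous in $J$.
They are $1$-Lipschitz for the total variation norm, and they do not
decrease when the partition is refined.
We fix increasing sequences of partitions $\xi_n$ of $X$ and $\cP_n$
of $M$ which generate the Borel $\sigma$-algebras.

\begin{lemma}
  \label{le:graph}
  Let $f$ be an automorphism of $(M,m)$.
  Suppose that $J \in \cJ$ is invariant by $T \times f$, and that
  $e(J,\cP_n) = e(J,\xi_n) = 0$ for all $n$.
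  Then $(X,\mu,T)$ and $(M,m,f)$ are isomorphic.
\end{lemma}

\begin{proof}
  For $P \in \cP_n$, the set $X \times P$ is a limit in $J$-measure of
  sets of the form $E \times M$, so it equals such a set modulo $J$.
  The same holds with the roles of $X$ and $M$ exchanged.
  Thus each of the two coordinates generates the whole
  $\sigma$-algebra of $X \times M$ modulo $J$.
  Since the spaces are standard, both projections are isomorphisms,
  and they carry $T \times f$ to $T$ and to $f$.
\end{proof}

\subsection{Towers}

By a \emph{periodic map of period $q$} we mean a map
$f = kR_{p/q}k^{-1}$, with $k \in \cG$ and $p$ prime to $q$.
A \emph{base} for $f$ is a pair $(G,\lambda)$, where $G$ is a Borel
set of positive area with $G, fG, \dotsc, f^{q-1}G$ disjoint, and
$\lambda$ is a measure on $X \times G$ with marginals $m(G)\mu$ and
$m|_G$.
It determines the element of $\cJ$
\begin{equation}
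  \label{eq:coupling}
  J(f,\lambda)
  =
  \sum_{i=0}^{q-1} (T \times f)^i_* \lambda
  +
  \mu \times m|_{M \setminus (G \cup \dotsb \cup f^{q-1}G)}.
\end{equation}
The last term is invariant by $T \times f$, and therefore
\begin{equation}
  \label{eq:almost_invariant}
  \tvnorm{(T \times f)_* J(f,\lambda) - J(f,\lambda)}
  \leq
  2m(G)
  \leq
  \frac{2}{q}.
\end{equation}

\begin{lemma}
  \label{le:trimming}
  Let $(G,\lambda)$ be a base for $f$, and $G_1 \subset G$ a Borel set
  of positive area.
  There is a base $(G_1,\lambda_1)$ such that
  \begin{equation*}
    \tvnorm{J(f,\lambda_1) - J(f,\lambda)}
    \leq
    4q\, m(G \setminus G_1).
  \end{equation*}
\end{lemma}

\begin{proof}
  Let $t = m(G_1)/m(G)$ and $\delta = m(G \setminus G_1)$.
  The marginals of $t\lambda|_{X \times G_1}$ are bounded above by
  $m(G_1)\mu$ and $m|_{G_1}$.
  Both deficits have mass $(1-t)m(G_1) \leq \delta$.
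  Add to $t\lambda|_{X \times G_1}$ a measure which has the deficits
  as marginals, and call the sum $\lambda_1$.
  Then $\tvnorm{\lambda_1 - \lambda} \leq 3\delta$, while the last
  term of \eqref{eq:coupling} changes by $q\delta$.
\end{proof}

\begin{definition}[Tower]
  A \emph{tower} $\tau = (f,q,V,G,\lambda)$ consists of a periodic map
  $f$ of period $q$, a connected open set $V$ with
  $\overline{V} \subset M \setminus Z$ and
  $\overline{V}, f\overline{V}, \dotsc, f^{q-1}\overline{V}$ disjoint,
  and a base $(G,\lambda)$ for $f$ with $G \subset V$.
  We write $J_\tau = J(f,\lambda)$ and
  \begin{equation*}
    \omega(\tau) = \sup_{v \in G} \wnorm{\sigma_f^q(v) - m},
    \qquad
    \Omega(\tau) = \sup_{y \in M} \dist(\sigma_f^q(y), \Delta).
  \end{equation*}
\end{definition}

The set $V$ is where we shall be allowed to make large changes to $f$.
The numbers $\omega$ and $\Omega$, and the next two lemmas, are needed
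only for the control of invariant measures.
The first lemma will let us make $\omega$ small.

\begin{lemma}
  \label{le:columns}
  Suppose that $T$ is ergodic.
  Let $\eta > 0$, let $\cP$ be a partition of $M$ such that
  $\wnorm{\delta_y - \delta_{y'}} \leq \eta$ whenever
  $\cP(y) = \cP(y')$, and let $\beta \colon X \to \cP$ be measurable.
  There is $q_*$ such that every tower with $q \geq q_*$ and
  $J_\tau\{\cP(y) \neq \beta(x)\} < \eta$ satisfies
  \begin{equation*}
    q \int_G \wnorm{\sigma_f^q(v) - m} \, dm(v) \leq 7\eta.
  \end{equation*}
\end{lemma}

\begin{proof}
  Choose a point in each atom of $\cP$, and let $u(x)$ be the Dirac
  measure at the point chosen in $\beta(x)$.
  Put $\bar u = \int u \, d\mu$ and
  $u_q = \frac{1}{q}\sum_{i=0}^{q-1} u \circ T^i$.
  By the ergodic theorem, there is $q_*$ such that
  $\int \wnorm{u_q - \bar u} \, d\mu \leq \eta$ for $q \geq q_*$.
  For a tower as in the statement,
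  \begin{equation*}
    \int \wnorm{\delta_y - u(x)} \, dJ_\tau \leq \eta + 2\eta,
  \end{equation*}
  and in particular $\wnorm{\bar u - m} \leq 3\eta$.
  Therefore,
  \begin{align*}
    q \int \wnorm{\sigma_f^q(v) - m} \, d\lambda
    &\leq
    \sum_{i=0}^{q-1}
    \int \wnorm{\delta_{f^i v} - u(T^i x)} \, d\lambda
    +
    q\,m(G) \int \wnorm{u_q - m} \, d\mu
    \\
    &\leq
    3\eta + 4\eta.
    \qedhere
  \end{align*}
\end{proof}

The second lemma says that a bound on $\Omega$ survives an arbitrary
change inside $V$.
It is important that $\delta$ does not depend on this change.

\begin{lemma}
  \label{le:stability}
  Given a tower $\tau$ and $\varepsilon > 0$, there is $\delta > 0$,
  depending only on $f$, $V$ and $\varepsilon$, with the following
  property.
  Let $b$ be a homeomorphism of $M$ equal to the identity outside $V$,
  and let $a$ and $a'$ be homeomorphisms which move no point by more
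  than $\delta$.
  Then every probability measure $\nu$ invariant by
  $\widetilde{f} = a' \circ b \circ f \circ a$ satisfies
  $\dist(\nu,\Delta) \leq \Omega(\tau) + \varepsilon$.
\end{lemma}

\begin{proof}
  Let $\Gamma \subset M \times M$ be the union of the graph of $f$ and
  $f^{-1}\overline{V} \times \overline{V}$.
  It is a compact set which contains the graph of $b \circ f$.
  Fix an integer $N \geq 2$ with $3/N < \varepsilon$, and consider a
  sequence $y_0, \dotsc, y_{Nq-1}$ with $(y_j,y_{j+1}) \in \Gamma$ for
  every $j$.
  If the $f$-orbit of $y_0$ misses $\overline{V}$, the sequence
  follows this orbit.
  Otherwise, it enters $\overline{V}$ at a time $t < q$.
  From then on it returns to $\overline{V}$ exactly every $q$ steps,
  and runs through a complete $f$-orbit between returns.
  In both cases, after the removal of $q$ terms, the sequence consists
  of $N-1$ complete $f$-orbits.
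  Since $\Delta$ is convex, its empirical measure is within
  $\Omega(\tau) + 2/N$ of $\Delta$.

  By compactness, there is $\delta > 0$ such that the bound
  $\Omega(\tau) + 3/N$ holds for every sequence of length $Nq$ whose
  consecutive pairs are within $\delta$ of $\Gamma$, in the maximum
  distance.
  Orbits of $\widetilde{f}$ are of this kind, because
  $(y,\widetilde{f}y)$ is within $\delta$ of $(ay, bfay) \in \Gamma$.
  Finally, $\nu = \int \sigma_{\widetilde{f}}^{Nq}(y) \, d\nu(y)$, and
  the distance to $\Delta$ is a continuous convex function.
\end{proof}

\section{Realization Theorem}
\label{sec:main}

We can now state the main result.
Its proof comes after Proposition \ref{prop:step}, which is the
inductive step.

\begin{theorem}
  \label{th:main}
  Let $T$ be an aperiodic automorphism of a standard probability space
  $(X,\mu)$, let $M$ be $\TT^2$ or $S^2$, and let $B_0, B_1, \dotsc$
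  be disjoint non empty open subsets of $M \setminus Z$.
  There are $F \in \cG$, arbitrarily close to the identity, and
  $b_n \in \cG(B_n)$, with $\diam(\supp b_n) \to 0$, having the
  following properties.
  Let $b$ be the homeomorphism equal to $b_n$ on each $B_n$ and to the
  identity elsewhere, and let $f = b \circ F$.
  Then,
  \begin{enumerate}
    \item
      $(M,m,f)$ is isomorphic to $(X,\mu,T)$.
    \item
      If $T$ is ergodic, the set of $f$-invariant probability measures
      is $\Delta$.
  \end{enumerate}
\end{theorem}

\begin{proposition}
  \label{prop:step}
  Let $\tau = (f,q,V,G,\lambda)$ be a tower, $\cU \subset \cJ$ an open
  neighborhood of $J_\tau$, $\cN \subset \cG$ a neighborhood of the
  identity, and $B \subset M \setminus Z$ a non empty open set.
  Let $\xi$ and $\cP$ be partitions of $X$ and $M$, and let
  $\eta > 0$.
  There is a tower $\tau' = (f',q',V',G',\lambda')$ such that
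  \begin{enumerate}
    \item
      $f' = b \circ f \circ a$, with $a \in \cN$ and $b \in \cG(V)$.
    \item
      $V' \subset B$, $q' > 1/\eta$ and $q'\,m(G') > 1/2$.
    \item
      $J_{\tau'} \in \cU$, $e(J_{\tau'},\cP) < \eta$ and
      $e(J_{\tau'},\xi) < \eta$.
    \item
      $\Omega(\tau') \leq 2\omega(\tau) + \eta$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  We begin with some reductions.
  Pick $w \in B$.
  By Lemma \ref{le:trimming}, we may replace $G$ by a compact subset
  which misses the $f$-orbit of $w$, keeping $J_\tau$ in $\cU$ and
  without increasing $\omega(\tau)$.
  The complement of this finite orbit in $V$ is connected.
  So there is a connected open set $V_1 \supset G$ whose closure lies
  in that complement.
  Replacing $B$ by a small neighborhood of $w$, we may assume that
  $\overline{B}$ misses every $f^i\overline{V}_1$.
  Refining $\xi$ and $\cP$ and decreasing $\eta$, we may also assume
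  that $\eta < 1$, and that $\cU$ contains every $J \in \cJ$ such that
  \begin{equation*}
    |J(E \times P) - J_\tau(E \times P)| < \eta
    \quad
    \text{for all } E \in \xi,\ P \in \cP.
  \end{equation*}
  Put $\varepsilon = \eta/20$.
  Elements of $\cG$ act by uniformly continuous maps on probability
  measures, and fix $\Delta$ pointwise.
  So Lemma \ref{le:equidistribution} allows us to write
  $f = kR_{p/q}k^{-1}$ with
  $\dist(k_*\ell_r,\Delta) < \varepsilon$ for every $r$.

  Let $I$ be the disjoint union of $\{0,\dotsc,q-1\}$ and $\cP$.
  For $g \in \cG$ close to $f$, the sets $G, gG, \dotsc, g^{q-1}G$ are
  disjoint, and we define $\cQ_g \colon M \to I$ by
  \begin{equation*}
    \cQ_g(y)
    =
    \begin{cases}
      i, & y \in g^iG \text{ with } 0 \leq i < q,
      \\
      \cP(y), & \text{otherwise.}
    \end{cases}
  \end{equation*}
  We denote by $J_g$ the measure given by \eqref{eq:coupling} with $g$
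  in place of $f$, and with the same $q$, $G$ and $\lambda$.

  By Lusin's theorem, $\cQ_f \circ k$ is uniformly continuous on a
  compact set of area greater than $1 - \varepsilon/2$.
  Hence there is $\delta > 0$ with the following property.
  Call two random points $z, z'$ of $M$ \emph{close} when each has law
  $m$ and $d(z,z') \leq \delta$ almost surely.
  Then, for close random points,
  \begin{equation}
    \label{eq:lusin}
    \PP\{\cQ_f(kz) \neq \cQ_f(kz')\} < \varepsilon.
  \end{equation}
  Take $L$ so large that two points whose coordinates differ by at
  most $1/L$ are within distance $\delta$, and that Lemma
  \ref{le:spiral} applies to $q$, $\varepsilon$ and $k^{-1}B$.
  Let $c$ be given by that lemma, and put $\phi = k \circ c$.
  Then $f = \phi R_{p/q} \phi^{-1}$.

  Now we perturb the rotation number.
  Let $\alpha = p'/q' \neq p/q$ be an irreducible fraction, and
  \begin{equation*}
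    g = \phi R_\alpha \phi^{-1}.
  \end{equation*}
  As $\alpha \to p/q$, we have $g \to f$ in $\cG$ and
  $q' \to \infty$.
  So we can fix $\alpha$ such that the following conditions hold.
  \begin{enumerate}
    \item[(a)]
      $a = f^{-1} \circ g$ belongs to $\cN$, and
      $q' > \max(L, q/\varepsilon)$.
    \item[(b)]
      The sets $\overline{B}, \overline{V}_1, g\overline{V}_1, \dotsc,
      g^{q-1}\overline{V}_1$ are disjoint, and
      $g^q\overline{V}_1 \subset V$.
    \item[(c)]
      $m\{\cQ_g \neq \cQ_f\} < \varepsilon$, and
      $|J_g(E \times P) - J_\tau(E \times P)| < \varepsilon$ for
      $E \in \xi$ and $P \in \cP$.
    \item[(d)]
      $\wnorm{\sigma_g^q(v) - m} < \omega(\tau) + \varepsilon$ for
      every $v \in G$.
    \item[(e)]
      $\bigl\|\sigma_g^{q'}(\phi(\theta,r)) - \phi_*\ell_r\bigr\|_w
      < \varepsilon$ for every $(\theta,r)$.
    \item[(f)]
      $\phi(Lr + u, r) \in B$ whenever
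      $\varepsilon \leq r \leq 1-\varepsilon$ and
      $0 \leq u \leq 1/q'$.
  \end{enumerate}
  Since $\tvnorm{c_*\ell_r - \ell_r} \leq 2\varepsilon$, condition (e)
  gives
  \begin{equation}
    \label{eq:g_orbits}
    \dist(\sigma_g^{q'}(y), \Delta) \leq 4\varepsilon
    \quad
    \text{for every } y \in M.
  \end{equation}
  Since $m(\supp c) \leq \varepsilon$, condition (c) shows that
  $\cQ_g \circ \phi$ and $\cQ_f \circ k$ differ on a set of area at
  most $2\varepsilon$.
  So, by \eqref{eq:lusin}, close random points satisfy
  \begin{equation}
    \label{eq:close}
    \PP\{\cQ_g(\phi z) \neq \cQ_g(\phi z')\} < 5\varepsilon.
  \end{equation}

  Next, we copy to $X$ the names of the points of $G$.
  For $v \in G$, let
  \begin{equation*}
    \name(v) = \bigl(\cP(v), \cP(gv), \dotsc, \cP(g^{q-1}v)\bigr)
    \in \cP^q,
  \end{equation*}
  where $\cP^q$ is the Cartesian power.
  Since $\mu$ has no atoms and the first marginal of $\lambda$ is
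  $m(G)\mu$, there is a measurable map
  $\kappa = (\kappa_0,\dotsc,\kappa_{q-1}) \colon X \to \cP^q$ such
  that
  \begin{equation}
    \label{eq:kappa}
    m(G)\, \mu(E \cap \{\kappa = \mathbf{n}\})
    =
    \lambda(E \times \{\name = \mathbf{n}\})
  \end{equation}
  for every $\mathbf{n} \in \cP^q$ and every atom $E$ of
  $\xi \vee T^{-1}\xi \vee \dotsb \vee T^{-(q-1)}\xi$.
  Define $\Lambda \colon X \times I \to \cP$ by
  \begin{equation*}
    \Lambda(x,i) = \kappa_i(T^{-i}x)
    \text{ for } 0 \leq i < q,
    \qquad
    \Lambda(x,P) = P
    \text{ for } P \in \cP.
  \end{equation*}
  For $E \in \xi$, $P \in \cP$ and $0 \leq i < q$, equation
  \eqref{eq:kappa} gives
  \begin{equation*}
    m(G)\,\mu\{x \in E : \Lambda(x,i) = P\}
    =
    \lambda(T^{-i}E \times g^{-i}P).
  \end{equation*}
  Consequently,
  \begin{equation}
    \label{eq:label}
    J_g(E \times P)
    =
    \sum_{\iota \in I}
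    m\{\cQ_g = \iota\}\,
    \mu\{x \in E : \Lambda(x,\iota) = P\}.
  \end{equation}
  Let $\Xi$ be the partition of $X$ according to the values of
  $\xi(T^jx)$ and $\kappa(T^jx)$ for $|j| \leq q'$.

  \begin{claim}
    \label{cl:chi}
    There is a measurable map $\chi \colon X \to M$, with law $m$ and
    independent of $\Xi$, such that for all $x$ outside a set of
    measure less than $\varepsilon$,
    \begin{equation*}
      \chi(T^jx) = R_\alpha^j \chi(x)
      \quad
      \text{for } 0 \leq j < q'.
    \end{equation*}
  \end{claim}

  By Rokhlin's lemma, there are $N > q'$ and disjoint sets
  $Y, TY, \dotsc, T^{N-1}Y$ such that the first $N - q'$ of them have
  total measure greater than $1 - \varepsilon$.
  On the intersection of $Y$ with each atom of
  $\Xi \vee \dotsb \vee T^{-(N-1)}\Xi$, define $\chi$ so that its
  conditional law is $m$.
  Put $\chi(T^jx) = R_\alpha^j\chi(x)$ for $x \in Y$ and $0 < j < N$.
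  On the part of each atom of $\Xi$ which has not yet been covered,
  define $\chi$ again with conditional law $m$.
  Since $R_\alpha$ preserves $m$, the conditional law of $\chi$ on
  each atom of $\Xi$ is $m$, and the claim follows.

  \medskip
  Consider the spiral strip
  \begin{equation*}
    W = \{(Lr + u, r) : 0 < r < 1,\ 0 \leq u < 1/q'\}.
  \end{equation*}
  Its $q'$ iterates under $R_\alpha$ partition $A$.
  From now on, $\PP$ is the product of $\mu$ with the uniform
  probability on $\{0,\dotsc,q'-1\}$, and $(x,j)$ denotes a point of
  this product space.

  \begin{claim}
    \label{cl:zeta}
    There is an isomorphism
    $\zeta \colon (X,\mu) \to (\phi W, q'm|_{\phi W})$ such that,
    writing $z_j(x) = g^j\zeta(x)$, each function $\cQ_g \circ z_j$
    with $0 \leq j < q'$ is independent of $\Xi$, and
    \begin{equation}
      \label{eq:phase}
      \PP\{\cQ_g(z_j(x)) \neq \cQ_g(\phi\chi(T^jx))\} < 6\varepsilon.
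    \end{equation}
  \end{claim}

  For $\theta, r \in [0,1)$, and with $\{Lr\}$ the fractional part of
  $Lr$, put
  \begin{equation*}
    \Pi(\theta,r)
    =
    (\theta',r')
    =
    \left(
      \theta + \frac{\{Lr\}}{q'},\
      \frac{\lfloor Lr \rfloor + \theta}{L}
    \right).
  \end{equation*}
  Under $m$, the variable $r'$ is uniform on $[0,1)$, while
  $\theta' - Lr' \equiv \{Lr\}/q'$ is uniform on $[0,1/q')$ and
  independent of $r'$.
  So $\Pi$ sends $m$ to $q'm|_W$.
  It changes each coordinate by at most $1/L$, and hence it moves
  points by at most $\delta$.

  The map $\phi \circ \Pi \circ \chi$ sends $\mu$ to $q'm|_{\phi W}$,
  and the itinerary $(\cQ_g(g^jy))_{0 \leq j < q'}$ of a point $y$
  takes finitely many values.
  So there is an isomorphism $\zeta$ such that $\zeta(x)$ has the same
  itinerary as $\phi\Pi\chi(x)$.
  That is,
  \begin{equation*}
    \cQ_g(z_j(x)) = \cQ_g(\phi R_\alpha^j \Pi\chi(x))
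    \quad
    \text{for } 0 \leq j < q'.
  \end{equation*}
  The right side is a function of $\chi(x)$, so it is independent of
  $\Xi$.
  Under $\PP$, the random points $R_\alpha^j\Pi\chi(x)$ and
  $R_\alpha^j\chi(x)$ both have law $m$.
  They are close, because $R_\alpha$ is an isometry.
  Now \eqref{eq:phase} follows from \eqref{eq:close} and Claim
  \ref{cl:chi}.

  \medskip
  Notice that $(x,j) \mapsto z_j(x)$ is an isomorphism from the
  product space onto $(M,m)$.
  Given an automorphism $h$ of $(M,m)$ equal to the identity outside
  $V_1$, let $\widehat{h}$ be the automorphism equal to $g^ihg^{-i}$
  on $g^iV_1$ for $0 \leq i < q$, and to the identity elsewhere.
  Let $K_h \in \cJ$ be the law under $\PP$ of
  \begin{equation*}
    \bigl(T^jx,\ \widehat{h}(z_j(x))\bigr).
  \end{equation*}
  Here the second coordinate determines $(x,j)$, and so
  $e(K_h,\xi) = 0$.

  \begin{claim}
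    \label{cl:measurable}
    There is an automorphism $h$, equal to the identity outside $G$,
    such that, for all $E \in \xi$ and $P \in \cP$,
    \begin{equation}
      \label{eq:goal}
      |K_h(E \times P) - J_\tau(E \times P)| < 2\varepsilon
      \quad \text{and} \quad
      e(K_h,\cP) < 7\varepsilon.
    \end{equation}
  \end{claim}

  Give to each point $v = z_j(x)$ of $G$ the new name
  $\name'(v) = \kappa(T^jx)$.
  The event $z_j(x) \in G$ is the event $\cQ_g(z_j(x)) = 0$, which is
  independent of $\Xi$.
  So, for every $\mathbf{n} \in \cP^q$,
  \begin{align*}
    m\{\name' = \mathbf{n}\}
    &=
    \frac{1}{q'} \sum_{j=0}^{q'-1}
    \mu\{z_j \in G\}\, \mu\{\kappa = \mathbf{n}\}
    \\
    &=
    m(G)\,\mu\{\kappa = \mathbf{n}\}
    =
    m\{\name = \mathbf{n}\},
  \end{align*}
  where the last equality comes from \eqref{eq:kappa}.
  Thus there is an automorphism $h$ of $G$ with
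  ${\name} \circ h = \name'$, and we extend it by the identity.
  For $q \leq j < q'$, we have
  \begin{equation}
    \label{eq:read}
    \cP\bigl(\widehat{h}(z_j(x))\bigr)
    =
    \Lambda\bigl(T^jx, \cQ_g(z_j(x))\bigr).
  \end{equation}
  In fact, if $z_j(x) \in g^iG$ with $0 \leq i < q$, then
  $v = z_{j-i}(x)$ lies in $G$ and $\widehat{h}(z_j(x)) = g^i(hv)$.
  The atom of this point is the entry of index $i$ in
  $\name(hv) = \kappa(T^{j-i}x)$.
  If $z_j(x)$ lies in none of the sets $g^iG$, then it is fixed by
  $\widehat{h}$, and both sides equal $\cP(z_j(x))$.

  For fixed $j$ and $\iota \in I$, the set of $x$ such that
  $T^jx \in E$ and $\Lambda(T^jx,\iota) = P$ is a union of atoms of
  $\Xi$, and its measure does not depend on $j$.
  By Claim \ref{cl:zeta} and \eqref{eq:label},
  \begin{equation*}
    \PP\bigl\{T^jx \in E,\ \Lambda(T^jx,\cQ_g(z_j(x))) = P\bigr\}
    =
    J_g(E \times P).
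  \end{equation*}
  Since $\PP\{j < q\} < \varepsilon$, the first inequality in
  \eqref{eq:goal} follows from \eqref{eq:read} and (c).
  For the second one, take
  $\beta(x) = \Lambda(x,\cQ_g(\phi\chi(x)))$.
  By \eqref{eq:read} and \eqref{eq:phase}, the atom of
  $\widehat{h}(z_j(x))$ differs from $\beta(T^jx)$ with probability
  less than $7\varepsilon$.

  \begin{claim}
    \label{cl:smooth}
    There is $h \in \cG(V_1)$ which satisfies \eqref{eq:goal} and such
    that
    \begin{equation}
      \label{eq:blocks}
      \wnorm{\sigma_g^q(hv) - \sigma_g^q(v)}
      \leq
      2\omega(\tau) + 2\varepsilon
    \end{equation}
    holds at all but at most two points $v$ of each $g$-orbit.
  \end{claim}

  Let $h_*$ be the automorphism of Claim \ref{cl:measurable}.
  Apply Lemma \ref{le:smoothing} to $\phi^{-1}V_1$, $\phi^{-1}G$ and
  $\phi^{-1}h_*\phi$, with $D$ prime to $q'$ and $1 - s < 1/q'$.
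  Conjugating the result back by $\phi$, we get $h \in \cG(V_1)$.
  As $\gamma \to 0$, the maps $\widehat{h}$ converge in measure to
  $\widehat{h_*}$, and so $K_h \to K_{h_*}$.
  The conditions in \eqref{eq:goal} are open, so they hold for small
  $\gamma$.
  The inequality in (d) persists on a neighborhood of $G$, and
  $\sigma_g^q$ is uniformly continuous.
  So, for small $\gamma$, item 2 of Lemma \ref{le:smoothing} gives
  \eqref{eq:blocks} for every $v \notin \phi\,\Sigma(D,s)$.
  By Lemma \ref{le:margin}, each $g$-orbit has at most two points in
  $\phi\,\Sigma(D,s)$, which proves the claim.

  \medskip
  With this $h$, put $H = \widehat{h} \in \cG$ and
  \begin{equation*}
    f' = H \circ g \circ H^{-1},
  \end{equation*}
  which is a periodic map of period $q'$.
  Writing $h_i = g^ihg^{-i}$, we have $H = h_0h_1 \dotsm h_{q-1}$ and
  $gHg^{-1} = h_1 \dotsm h_q$.
  Within each of these products the factors have disjoint supports.
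  Hence,
  \begin{equation*}
    f'
    =
    H (gHg^{-1})^{-1} g
    =
    (h_0h_q^{-1}) \circ f \circ a.
  \end{equation*}
  By (b), the map $b = h_0h_q^{-1}$ belongs to $\cG(V)$.
  This gives item 1.

  If $y \in M \setminus Z$, then
  \begin{equation*}
    \sigma_{f'}^{q'}(Hy) - \sigma_g^{q'}(y)
    =
    \frac{q}{q'}
    \sum_v \bigl(\sigma_g^q(hv) - \sigma_g^q(v)\bigr),
  \end{equation*}
  where $v$ runs over the points of the $g$-orbit of $y$ which lie in
  $V_1$.
  By (b), there are at most $q'/q$ such points.
  So the norm of the right side is at most
  $2\omega(\tau) + 2\varepsilon + 4q/q'$.
  Together with \eqref{eq:g_orbits} and (a), this shows that every
  $\sigma_{f'}^{q'}(Hy)$ is within $2\omega(\tau) + 10\varepsilon$ of
  $\Delta$.
  Since the points of $Z$ are fixed by $f'$, item 4 holds for any
  tower over $f'$.

  It remains to choose the base.
  Let
  \begin{equation*}
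    V' = G'
    =
    \phi
    \bigl\{
      (Lr + u, r) :
      \varepsilon < r < 1-\varepsilon,\
      0 < u < (1-\varepsilon)/q'
    \bigr\}.
  \end{equation*}
  This is a connected open set whose closure has $q'$ disjoint
  iterates under $g$.
  By (f), its closure lies in $B$, where $H$ is the identity.
  So the sets $f'^j\overline{V'} = Hg^j\overline{V'}$, with
  $0 \leq j < q'$, are also disjoint.
  Moreover, $q'm(G') \geq 1 - 3\varepsilon$, and item 2 holds.

  The set $H\phi W$, with the measure
  $\lambda_0 = \frac{1}{q'}(\id, H \circ \zeta)_*\mu$, is a base for
  $f'$, and $J(f',\lambda_0) = K_h$.
  Since $G' \subset H\phi W$, Lemma \ref{le:trimming} provides a base
  $(G',\lambda')$ for which
  $\tvnorm{J_{\tau'} - K_h} \leq 12\varepsilon$.
  Item 3 now follows from \eqref{eq:goal} and from $e(K_h,\xi) = 0$,
  because $\eta = 20\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
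  We construct towers $\tau_n = (f_n,q_n,V_n,G_n,\lambda_n)$ with
  $V_n \subset B_n$, and write $J_n = J_{\tau_n}$.
  The first one has $f_0 = \id$, $q_0 = 1$, a disc $V_0 = G_0$ with
  closure in $B_0$, and $\lambda_0 = \mu \times m|_{G_0}$.
  Each $\tau_{n+1}$ comes from $\tau_n$ by Proposition
  \ref{prop:step}, followed at some steps by Lemma \ref{le:trimming},
  which changes only the base.
  Thus,
  \begin{equation*}
    f_{n+1} = b_n \circ f_n \circ a_n,
    \qquad
    b_n \in \cG(V_n),
  \end{equation*}
  and $f_n = b_{n-1} \dotsm b_0 F_n$, where
  $F_n = a_0 \dotsm a_{n-1}$.

  We first describe the choices which make the maps converge.
  Fix a complete distance on $\cG$ and a number $\varepsilon_0 > 0$.
  Let $\delta_n \leq 2^{-n}$ be given by Lemma \ref{le:stability} for
  $\tau_n$ and $\varepsilon = 1/(n+1)$, with
  $\delta_n \leq \delta_{n-1}$ when $n \geq 1$.
  In applying Proposition \ref{prop:step} to $\tau_n$, we always take
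  $\eta < 1/(n+1)$, and $B \subset B_{n+1}$ of diameter less than
  $\delta_n$.
  We take $\cN$ so small that $a_n$ moves no point by more than
  $2^{-n-1}\delta_n$, and that the distance from $F_n$ to $F_{n+1}$ is
  less than $2^{-n-1}\varepsilon_0$.

  With these choices, $F_n$ converges to some $F \in \cG$ within
  $\varepsilon_0$ of the identity.
  The sets $V_n$ are disjoint and their diameters tend to zero.
  So the products $b_{n-1} \dotsm b_0$ and their inverses converge
  uniformly to $b$ and $b^{-1}$, and $b$ is an area preserving
  homeomorphism.
  It follows that $f_n \to f = b \circ F$ uniformly.
  Let $b_{>n}$ be equal to $b_l$ on $V_l$ for $l > n$, and to the
  identity elsewhere.
  Then,
  \begin{equation*}
    f = b_{>n} \circ b_n \circ f_n \circ (F_n^{-1}F),
  \end{equation*}
  and neither $b_{>n}$ nor $F_n^{-1}F$ moves any point by more than
  $\delta_n$.
  By Lemma \ref{le:stability}, every $f$-invariant probability measure
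  $\nu$ satisfies
  \begin{equation}
    \label{eq:nu}
    \dist(\nu,\Delta) \leq \Omega(\tau_n) + \frac{1}{n+1}
    \quad
    \text{for all } n.
  \end{equation}

  The remaining choices are made two steps at a time.
  Let $n$ be even, and suppose that we have $\tau_n$ and an open
  neighborhood $\cU_n$ of $J_n$, starting with $\cU_0 = \cJ$.
  Take $0 < t < 1/(n+2)$ such that $\cU_n$ contains the open
  $\rho$-ball of radius $2t$ around $J_n$, and let $\eta = t^2/28$.
  Take a partition $\cP$ which refines $\cP_n$ and satisfies the
  hypothesis of Lemma \ref{le:columns} for this $\eta$.
  Proposition \ref{prop:step} gives a tower $\tau_{n+1}$ and a map
  $\beta \colon X \to \cP$ such that $J_{n+1}$ lies in the open set
  \begin{equation*}
    \cO
    =
    \bigl\{
      J \in \cJ :
      \rho(J,J_n) < t,\
      J\{\cP(y) \neq \beta(x)\} < \eta,\
      e(J,\xi_n) < \eta
    \bigr\}.
  \end{equation*}
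  Applying the proposition again, now to $\tau_{n+1}$, we get a tower
  $\tau$ with $J_\tau \in \cO$, whose period $q$ is as large as we
  wish.
  If $T$ is not ergodic, let $\tau_{n+2} = \tau$.

  If $T$ is ergodic, we require $q \geq q_*$, with $q_*$ as in Lemma
  \ref{le:columns}.
  By that lemma, the points of the base $G$ of $\tau$ whose empirical
  measure over one period is at distance greater than $t$ from $m$
  form a set of area at most $7\eta/(tq) = t/(4q)$.
  This is less than $m(G)$, since $q\,m(G) > 1/2$.
  We remove this set by Lemma \ref{le:trimming}, and obtain a tower
  $\tau_{n+2}$ with
  \begin{equation}
    \label{eq:omega}
    \tvnorm{J_{n+2} - J_\tau} \leq t
    \quad \text{and} \quad
    \omega(\tau_{n+2}) \leq t < \frac{1}{n+2}.
  \end{equation}

  In both cases, $J_{n+2}$ belongs to the open set
  \begin{equation*}
    \left\{
      J \in \cU_n :
      e(J,\cP_n) < \frac{2}{n+2},\
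      e(J,\xi_n) < \frac{2}{n+2}
    \right\}.
  \end{equation*}
  Let $\cU_{n+2}$ be an open neighborhood of $J_{n+2}$, with diameter
  less than $1/(n+2)$ and closure contained in this set.
  This completes the construction.

  Along the even indices, $J_n$ converges to a coupling $J$ which lies
  in every $\overline{\cU}_n$.
  Since the prediction errors do not decrease under refinement,
  $e(J,\cP_l) = e(J,\xi_l) = 0$ for all $l$.
  Since $q_n \to \infty$ and $f_n \to f$ uniformly, inequality
  \eqref{eq:almost_invariant} shows that $J$ is invariant by
  $T \times f$.
  Item 1 follows from Lemma \ref{le:graph}.

  Suppose that $T$ is ergodic.
  By \eqref{eq:omega} and item 4 of Proposition \ref{prop:step},
  $\Omega(\tau_n) \to 0$ along the odd indices.
  So \eqref{eq:nu} shows that every $f$-invariant probability measure
  lies in $\Delta$.
  Conversely, $f$ preserves $m$ and fixes the points of $Z$, and item
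  2 follows.
\end{proof}

Theorem \ref{th:main} gives no bound on the derivatives of the maps
$b_n$.
On the other hand, the sets $B_n$ are arbitrary, and this is enough
for differentiability at the point where they accumulate.

\begin{corollary}
  \label{cor:one_point}
  Let $M$ be $\TT^2$ or $S^2$, and let $o \in M$.
  Every aperiodic automorphism $T$ is isomorphic to an area preserving
  homeomorphism $f$ of $M$ which fixes the points of $Z$ and has the
  following properties.
  \begin{enumerate}
    \item
      $f$ is a $C^\infty$ diffeomorphism from
      $M \setminus \{f^{-1}(o)\}$ onto $M \setminus \{o\}$.
    \item
      $f$ and $f^{-1}$ are differentiable at every point of $M$.
    \item
      If $T$ is ergodic and $M = \TT^2$, then $f$ is strictly ergodic.
      If $T$ is ergodic and $M = S^2$, then the ergodic invariant
      probability measures of $f$ are $m$ and the Dirac measures at
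      the two poles.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Choose disjoint discs $B_n$, with closures in
  $M \setminus (Z \cup \{o\})$, which converge to $o$ and satisfy
  $\diam B_n \leq \exp(-1/d(o,B_n))$.
  Let $f = b \circ F$ be given by Theorem \ref{th:main}.
  The family $(B_n)$ is locally finite in $M \setminus \{o\}$, so $b$
  is a $C^\infty$ diffeomorphism of $M \setminus \{o\}$.
  Also, $b(o) = o$ and
  \begin{equation*}
    d(b^{\pm 1}(y), y) \leq \exp(-1/d(o,y))
    \quad
    \text{for } y \neq o.
  \end{equation*}
  So $b$ and $b^{-1}$ are differentiable at $o$, where they are
  tangent to the identity to infinite order.
  This gives items 1 and 2.
  Item 3 follows from item 2 of Theorem \ref{th:main}.
  For minimality on the torus, notice that every non empty compact
  invariant set carries an invariant probability measure, and that $m$
  has full support.
\end{proof}

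\begin{remark}
  We do not claim that $f$ is $C^1$, or even H\"older, near its
  singular point.
  If $T$ has infinite entropy, then no model on a compact manifold is
  Lipschitz.
\end{remark}

\section{Application: open surfaces}
\label{sec:open}

When the singular point is a fixed point, its complement is an
invariant open surface on which the model is smooth.
This gives the result announced in the title.

\begin{theorem}
  \label{th:disc}
  Every aperiodic automorphism $T$ of a standard probability space is
  isomorphic to an area preserving $C^\infty$ diffeomorphism of the
  open unit disc $\DD$, and also to one of the open annulus
  $A = \TT \times (0,1)$, each surface being endowed with its
  normalized area.
  If $T$ is ergodic, the models can be chosen so that the area is the
  only invariant probability measure on $A$, and the only ergodic
  invariant probability measures on $\DD$ are the area and the Dirac
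  measure at the origin.
\end{theorem}

\begin{proof}
  Apply Corollary \ref{cor:one_point} on the sphere, with $o$ the pole
  $r = 1$.
  Since $f$ fixes both poles, it restricts to $C^\infty$
  diffeomorphisms of $S^2 \setminus \{o\}$ and of $A$.
  The map $(\theta,r) \mapsto \sqrt{r}\,e^{2\pi i\theta}$ is a
  $C^\infty$ diffeomorphism from $S^2 \setminus \{o\}$ onto $\DD$
  which carries $m$ to the normalized area.
  The invariant probability measures of each restriction are those of
  $f$ which give no mass to the removed points.
\end{proof}

\begin{remark}
  Using $(\theta,r) \mapsto \sqrt{-2\log(1-r)}\,e^{2\pi i\theta}$
  instead, we get a model on $\RR^2$ with the standard Gaussian
  measure.
  The dimension cannot be lowered.
  A diffeomorphism of the line or of the circle which preserves a
  positive probability density is conjugate to an isometry of an
  interval or of a circle.
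\end{remark}

To conclude, we compute the topological entropy of these models.
For a continuous map $f$ of a locally compact separable metrizable
space, let $h_{\mathrm{top}}(f)$ be the supremum of the entropies of
the open covers in which some member has compact complement.
The variational principle of Caldas and Patr\~ao (see \cite{cp}, which
extends \cite{hkr, patrao}) states that
\begin{equation}
  \label{eq:variational}
  h_{\mathrm{top}}(f) = \sup_\nu h_\nu(f),
\end{equation}
where $\nu$ runs over the invariant probability measures, and that
this number is also the least Bowen entropy of $f$ among the
compatible distances.

\begin{proposition}
  \label{prop:entropy}
  If $T$ is ergodic, the models of Theorem \ref{th:disc} have
  topological entropy $h_\mu(T)$.
  In particular, for every $t \in [0,\infty]$, there is an area
  preserving $C^\infty$ diffeomorphism of the open annulus with
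  topological entropy $t$ and no non empty compact invariant set.
\end{proposition}

\begin{proof}
  The entropy $h_\nu(f)$ is affine in $\nu$ and vanishes at a Dirac
  measure.
  So the first assertion follows from \eqref{eq:variational} and
  Theorem \ref{th:disc}.
  For the second, let $T$ be an irrational rotation if $t = 0$, and a
  Bernoulli shift of entropy $t$ otherwise.
  A non empty compact invariant subset of $A$ would carry an invariant
  probability measure different from the area.
\end{proof}

On a closed surface, a $C^{1+\alpha}$ diffeomorphism with positive
entropy has horseshoes (see \cite{katok}), and a smooth area
preserving Kolmogorov diffeomorphism is Bernoulli (see \cite{pesin}).
Both statements fail for area preserving $C^\infty$ diffeomorphisms of
the open annulus.
The first fails by Proposition \ref{prop:entropy}, and the second by
Theorem \ref{th:disc} applied to Ornstein's example in
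\cite{ornstein}.

\end{document}
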